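\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Singularities for monotone non-Newtonian fluids]{Finite time singularities for a class of monotone non-Newtonian fluid equations in $3D$ bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three dimensional incompressible fluids whose extra stress derives from a smooth, frame indifferent and uniformly convex potential of quartic growth. Monotonicity provides a unique global weak solution, and we show that this solution need not be regular, even for smooth data. First, we construct such a potential, whose stress is an arbitrarily small uniform perturbation of a third grade stress, together with a one-homogeneous solution of the associated Stokes system with discontinuous gradient. Then, we include the convective term and obtain a singular steady flow driven by a $C^\infty$ force. Finally, we use the stability estimate given by monotonicity to prove that a $C^\infty$ force brings the fluid from rest to this singular flow in finite time.
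\end{abstract}

\maketitle
\noindent{\footnotesize\textbf{MSC:} 35B44, 35B65, 35J47, 35Q35, 76A05.}

\section{Introduction}
The present work concerns the regularity of flows whose stress is a nonlinear monotone function of the rate of strain. In a bounded domain $D\subset\R^3$, the velocity $y$ and the pressure $\mathbf P$ satisfy
\begin{equation}\label{I}
\begin{cases}
\partial_ty+(y\cdot\nabla)y-\dv\Ss(A(y))+\nabla\mathbf P=F,\quad \dv y=0&\text{in }D\times(0,\infty),\\
y=0\ \text{ on }\partial D\times(0,\infty),\qquad y(0)=y_0,
\end{cases}
\end{equation}
where $A(y)=\nabla y+\nabla y^T$ and $\Ss=\nabla W$. Material frame indifference requires the potential $W$ to be isotropic, that is, to depend only on $\tr A^2$ and $\tr A^3$. Ladyzhenskaya \cite{Lad} proposed such equations as a substitute for the Navier--Stokes system, because a monotone stress of sufficiently fast growth yields a unique global weak solution, see also \cite{Lions}.

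Let us recall an example. For third grade fluids \cite{FR} with $\alpha_1=0$, the stress is $\nu A+\alpha A^2+\beta|A|^2A$ up to a pressure, and the potential is
\begin{equation}\label{third}
W_3(A)=\frac\nu2|A|^2+\frac\alpha3\tr A^3+\frac\beta4|A|^4,\qquad \nu,\beta>0,\quad\alpha^2<2\nu\beta .
\end{equation}
The normal stress term $\alpha A^2$ is not monotone, but under this restriction it is dominated by the other two \cite{HP}. Tahraoui and Cipriano \cite{TC} derived from this fact a stability estimate with an exponential weight, and used it to obtain well-posedness and ergodic invariant measures for the stochastic equations. For the long time behaviour of these and related models, which is studied within the class of weak solutions, we refer to \cite{Kin,PP}.

Concerning regularity, in two dimensions the velocity gradient is H\"older continuous under suitable growth conditions on $W$, see \cite{LS,KMS}. In three dimensions the general theory stops at partial regularity, see \cite{GM,FS} for steady flows and \cite{Ser} for unsteady ones. Whether singularities really occur is a long-standing question, see e.g.\ the survey \cite{MR}.

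For elliptic systems involving the full gradient, the situation is understood. Potentials depending only on $|\nabla u|$ give regular solutions \cite{Uhl}, whereas general smooth uniformly convex potentials do not. The first example is due to Ne\v cas \cite{Nec}, and examples in three variables were found by \v Sver\'ak and Yan \cite{SY} and by Mooney and Savin \cite{MS}. For parabolic systems see \cite{SJ}. These examples do not apply to \eqref{I}: they have no incompressibility constraint, and their potentials are not isotropic functions of the symmetric gradient. To our knowledge, no singular solution was known for a frame indifferent, smooth and uniformly convex potential, even for the steady Stokes system.

Our aim is to answer the regularity question, in the negative, for this class. Monotonicity enters twice. First, as in \eqref{third}, it leaves room for normal stresses, and we show that they can sustain a point singularity (Theorems \ref{T1} and \ref{T2}). Secondly, the stability estimate of \cite{TC} needs no smoothness of the two solutions being compared. This allows us to reach the singular flow in finite time by means of a smooth force (Theorem \ref{T3}).

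Several ideas are borrowed. As in \cite{SY,MS}, we build a homogeneous map first and the potential afterwards. The convective term is handled by Kondratiev's power-logarithmic expansions \cite{Kon}. The last step combines feedback on the low modes \cite{FP,AOT,CGJP} with shrinking time intervals, in the spirit of \cite{LR}.

The plan is the following. Section \ref{S2} contains the notations and the assumptions, and Section \ref{S3} the main results. In Section \ref{S4} we construct the homogeneous singular solution, and in Section \ref{S5} the steady flow with a smooth force. Section \ref{S6} deals with stability and with the formation of the singularity.

\section{Content of the study}\label{S2}
\subsection{Notations and the functional setting}
The domain $D$ has a $C^\infty$ boundary and contains the origin. We denote by $\M$ the space of symmetric traceless $3\times3$ matrices, with $A:B=\tr(AB)$, and by $A^\circ$ the traceless part of $A$. Gradients and Hessians of functions on $\M$ are taken in $\M$. Such a function is \emph{isotropic} if it is invariant under $A\mapsto OAO^T$, $O\in O(3)$. We write $\DD u=\frac12A(u)$ and $r=|x|$.

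Let $H$, $V$ and $X$ be the closures of the smooth, compactly supported, divergence free fields in $L^2(D)$, $H^1(D)$ and $W^{1,4}(D)$. The $L^p$ norm is $\|\cdot\|_p$, the $L^2$ product is $(\cdot,\cdot)$, and $b(u,v,w)=((u\cdot\nabla)v,w)$. The letter $C$ stands for constants which may change at each occurrence.

\subsection{Assumptions}
We consider the following conditions, with $c_1,c_2>0$.
\begin{itemize}
\item[$\mathcal H_1:$] $W\in C^\infty(\M)$ is isotropic, $W(0)=0$, $\nabla W(0)=0$ and $\nabla^2W\ge c_1$.
\item[$\mathcal H_2:$] $c_1(1+|A|^2)\le\nabla^2W(A)\le c_2(1+|A|^2)$ for all $A\in\M$.
\end{itemize}
Since $\int_0^1|A+tB|^2dt\ge|B|^2/12$, condition $\mathcal H_2$ gives $\nu_0>0$ such that
\begin{equation}\label{mono}
(\Ss(A+B)-\Ss(A)):B\ge\nu_0(|B|^2+|B|^4),\qquad A,B\in\M .
\end{equation}

\begin{lemma}
The potential $W_3$ satisfies $\mathcal H_1$ and $\mathcal H_2$.
\end{lemma}
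\begin{proof}
Set $\epsilon_0=1-|\alpha|/\sqrt{2\nu\beta}>0$. On $\M$ one has $|B^2|=|B|^2/\sqrt2$, hence
\[
\nabla^2W_3(A)[B,B]\ge(\nu-\sqrt2|\alpha||A|+\beta|A|^2)|B|^2\ge\epsilon_0(\nu+\beta|A|^2)|B|^2 .
\]
The other properties are clear.
\end{proof}

\section{Main results}\label{S3}
\begin{defi}
Let $y_0\in H$ and $F\in L^2_{loc}([0,\infty);L^2(D))$. A solution of \eqref{I} is a field $y\in C([0,\infty);H)\cap L^4_{loc}([0,\infty);X)$ with $\partial_ty\in L^{4/3}_{loc}([0,\infty);X')$ and $y(0)=y_0$, such that for a.e.\ $t$
\[
\langle\partial_ty,\phi\rangle+b(y,y,\phi)+(\Ss(A(y)),\nabla\phi)=(F,\phi)\quad\text{for all }\phi\in X .
\]
\end{defi}
Under $\mathcal H_1$ and $\mathcal H_2$ a solution exists, by Galerkin approximation and Minty's argument, see \cite{Lad,Lions} or \cite[Section 4]{TC}. The same is true if a bounded nonnegative linear operator on $H$ is added to the left-hand side. Uniqueness follows from Lemma \ref{stab} below.

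Our first result concerns the Stokes system. It applies to $W_0=W_3$ and to the Newtonian potential $W_0=\frac\nu2|A|^2$.

\begin{theorem}\label{T1}
Let $W_0$ satisfy $\mathcal H_1$ and let $\varepsilon>0$. There exists $W$ satisfying $\mathcal H_1$, equal to $W_0$ outside a compact subset of $\{0<|A|<\varepsilon\}$ and with $|\nabla W-\nabla W_0|\le\varepsilon$ on $\M$, such that the system
\[
\dv\nabla W(A(u))=\nabla\mathbf P,\qquad\dv u=0\quad\text{in }\mathcal D'(\R^3)
\]
has a solution which is smooth in $\R^3\setminus\{0\}$ and has the following form. The field $u$ is positively homogeneous of degree one and is not linear, and $\mathbf P=\Gamma\log r+\Pi(x/r)$ with $\Gamma>0$. In particular, $\nabla u$ is discontinuous at the origin.
\end{theorem}

In the next two statements, $W_0$ satisfies $\mathcal H_1$ and $\mathcal H_2$, for instance $W_0=W_3$, and $W,u$ are given by Theorem \ref{T1}. Then $W$ also satisfies $\mathcal H_1$ and $\mathcal H_2$.

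\begin{theorem}\label{T2}
There exist $F_*\in C_c^\infty(D)$ and a Lipschitz steady solution $y_*$ of \eqref{I} with force $F_*$, compactly supported in $D$ and smooth away from the origin, such that
\[
\nabla y_*(x)=\nabla u(x)+O(|x|)\quad\text{as }x\to0 .
\]
Thus $\nabla y_*$ has no limit at the origin. Moreover, every solution with force $F_*$ converges exponentially to $y_*$ in $H$.
\end{theorem}

\begin{theorem}\label{T3}
Let $T>0$ and $y_0\in H$. There exists $F\in C^\infty(\overline D\times[0,\infty))$, with $F=0$ for $t\le T/4$ and $F=F_*$ for $t\ge T$, such that the solution of \eqref{I} satisfies
\[
y(t)=y_*\quad\text{for all }t\ge T .
\]
In particular, for $y_0=0$, the solution vanishes on $[0,T/4]$ and $y(T)\notin C^1(D)$.
\end{theorem}

\begin{proof}
Theorem \ref{T1} is proved in Subsection \ref{SSpot}. Theorem \ref{T2} follows from Section \ref{S5} and Subsection \ref{SSstab}, and Theorem \ref{T3} is proved in Subsection \ref{SSfin}.
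\end{proof}

\begin{remark}
By Theorem \ref{T2}, the Dirac mass at $y_*$ is the only invariant probability measure of \eqref{I} with force $F_*$. Hence the invariant measures of a monotone fluid need not charge $C^1$ fields.
\end{remark}

\begin{remark}
Let us make the scope precise. Our potential depends on both invariants of $A$, and its Hessian is not close to that of $W_0$. The results do not decide regularity for stresses of the form $\mu(|A|)A$, nor for the unmodified potential \eqref{third}, nor for \eqref{I} with $F=0$. The gradient of $y_*$ is bounded. What fails is its continuity, together with the boundedness of the pressure.
\end{remark}

\section{A homogeneous singular solution}\label{S4}
We look for a stress of the form $\sigma\nabla\Lambda(\DD u)$, where $\Lambda$ is an isotropic norm and $\sigma$ is a prescribed increasing function of the polar angle $\theta$. If $\Lambda(\DD u)$ also increases with $\theta$, then $\sigma$ is an increasing function of $\Lambda$, and the stress derives from a convex potential. Our solution is a perturbation of uniaxial extension. It contains a thin cone around the positive axis in which $\sigma$ is very small, and which acts on the surrounding fluid as a line force.

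\subsection{The norm $\Lambda$}
Let $m\ge4$ be an even integer, to be fixed in Lemma \ref{lin}. Put $B_0=\mathrm{diag}(-\frac12,-\frac12,1)$ and
\[
\Lambda(B)=\Big(\frac{\tr B^m}{\tr B_0^m}\Big)^{1/m},\qquad N=\frac32\nabla\Lambda,\qquad\mu=\frac{3(m-1)}{2^{m-1}+1}.
\]
With an orthonormal frame $(a_1,a_2,a_3)$ we associate the matrices
\[
E_0=\tfrac32(a_3\otimes a_3)^\circ,\qquad E_1=a_1\otimes a_3+a_3\otimes a_1,\qquad E_2=\tfrac12(a_1\otimes a_1-a_2\otimes a_2).
\]

\begin{lemma}\label{norm}
The function $\Lambda$ is isotropic, and analytic on $\M\setminus\{0\}$. For $B\ne0$, the Hessian $\nabla^2\Lambda(B)$ is nonnegative with kernel $\R B$. Moreover $N(E_0)=E_0$, the differential of $N$ at $E_0$ maps $E_0,E_1,E_2$ to $0,E_1,\mu E_2$ respectively, and
\begin{equation}\label{taylor}
\Lambda(E_0+\gamma E_1+hE_2)=1+\tfrac23\gamma^2+\tfrac\mu6h^2+O(|\gamma|^3+|h|^3).
\end{equation}
\end{lemma}
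\begin{proof}
In an eigenbasis of $B$, the differential of $B\mapsto B^{m-1}$ multiplies the entry $(i,j)$ by $\sum_{k=0}^{m-2}\lambda_i^k\lambda_j^{m-2-k}$. This factor is positive unless $\lambda_i=\lambda_j=0$. A nonzero $B\in\M$ has at most one zero eigenvalue, and a nonzero element of $\M$ cannot be supported on a single diagonal entry. Hence $\tr B^m$ has a positive definite Hessian on $\M\setminus\{0\}$. It follows that $\nabla^2\Lambda(B)$ is positive on $\nabla\Lambda(B)^\perp$, and it annihilates $B$ by homogeneity.

Next, $N(B)=\frac32(B^{m-1})^\circ/(T_0\Lambda(B)^{m-1})$ with $T_0=1+2^{1-m}$. At $E_0$, the above factor is $\frac23T_0$ for $E_1$ and $(m-1)2^{2-m}$ for $E_2$. This gives the differential of $N$. Then \eqref{taylor} follows from $|E_1|^2=2$ and $|E_2|^2=\frac12$.
\end{proof}

The core of the paper is the following statement, proved in Subsections \ref{SSax}--\ref{SSmatch}.

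\begin{prop}\label{core}
There exist $m$, $\Lambda_1>1$, a function $\Sigma\in C^\infty([1,\Lambda_1])$ with $\Sigma,\Sigma'>0$, and a one-homogeneous divergence free field $u\in C^\infty(\R^3\setminus\{0\})$, such that $\Lambda(\DD u)$ has range $[1,\Lambda_1]$ and
\[
\dv\big(\Sigma(\Lambda(\DD u))N(\DD u)\big)=\nabla(\Gamma\log r+\Pi(x/r))\quad\text{in }\R^3\setminus\{0\},
\]
with $\Gamma>0$ and $\Pi$ smooth.
\end{prop}

\subsection{Axisymmetric equations}\label{SSax}
In spherical coordinates, let $u=r(f(\theta)\be_r+g(\theta)\be_\theta)$. It is divergence free if and only if $g'=-3f-g\cot\theta$. In that case, in the frame $(\be_\theta,\be_\varphi,\be_r)$,
\[
\DD u=fE_0+\gamma E_1+hE_2,\qquad\gamma=f'/2,\qquad h=-3f-2g\cot\theta .
\]
Given $\sigma(\theta)>0$ and $\Gamma\in\R$, we set $S=\sigma N(\DD u)$ and study the equation
\begin{equation}\label{rad}
x\cdot\dv S=\Gamma,\qquad\text{that is,}\qquad Q'=(\Gamma-3S_{rr})\sin\theta,\quad Q:=S_{r\theta}\sin\theta .
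\end{equation}
The remaining component of $\dv S$ has the form $r^{-1}\Pi'(\theta)\be_\theta$. So \eqref{rad} implies $\dv S=\nabla(\Gamma\log r+\Pi)$, and $\Pi$ is smooth on the sphere if $S$ is.

By Lemma \ref{norm}, $\partial_\gamma N_{r\theta}>0$ when $(f,h)\neq0$. There, $\gamma$ is locally a smooth function of $(f,h,Q/(\sigma\sin\theta))$, and \eqref{rad} is a regular differential system for $(f,g,Q)$ on $0<\theta<\pi$. It is invariant under multiplication of $u$ by positive constants. For $\sigma=1$ and $\Gamma=0$ it has the solution $\bar u=B_0x$, for which $f=1-\frac32\sin^2\theta$ and $h=\frac32\sin^2\theta$.

Near $\theta=0$ we use the unknowns $q=N_{r\theta}$ and $k=h/f$. By isotropy, $q$ is odd in $\gamma$, while $\Lambda$ and $N_{rr}$ are even. Hence, for $f>0$ and small $(q,k)$,
\[
\gamma/f=q\,n(q^2,k),\qquad\log(\Lambda/f)=L(q^2,k),\qquad N_{rr}=J(q^2,k),
\]
with analytic functions $n,L,J$. We denote by $L_1,L_2$ the partial derivatives of $L$. By \eqref{taylor} and Euler's identity, $n(0,0)=1$ and $L_1(0,0)=\frac23$, and the even functions $L(0,\cdot)$, $J(0,\cdot)$ satisfy
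\begin{equation}\label{LJ}
L(0,k)=\tfrac\mu6k^2+O(k^4),\qquad J(0,k)=1-\tfrac\mu6k^2+O(k^4).
\end{equation}
Since $h'=-3f'-2h\cot\theta-(h+3f)\tan\theta$, the equations become $(\log f)'=2qn$ and
\begin{equation}\label{qk}
\begin{aligned}
q'+q\cot\theta&=-q\sigma'/\sigma+\Gamma/\sigma-3J,\\
k'+2k\cot\theta&=-6qn-(3+k)\tan\theta-2qnk .
\end{aligned}
\end{equation}
Along a solution,
\begin{equation}\label{dL}
(\log\Lambda)'=2q(n+L_1q')+L_2k' .
\end{equation}

Let $q=\theta Z_1$, $k=\theta^2Z_2$, $Z=(Z_1,Z_2)$ and $\varrho=\Gamma/\sigma-Z_1\theta\sigma'/\sigma$. For $|Z|\le10$ and $\theta$ small, \eqref{qk} and \eqref{dL} read
\begin{gather}
\theta Z_1'=-2Z_1-3+\varrho+\theta^2R_1,\qquad\theta Z_2'=-4Z_2-6Z_1-3+\theta^2R_2,\label{Z}\\
(\log\Lambda)'=\theta\big[-\tfrac43Z_1(Z_1+\tfrac32)+\theta^2R_3+2Z_1L_1\varrho\big],\notag
\end{gather}
where the $R_i$ are analytic functions of $(\theta^2,Z)$. The field $\bar u$ corresponds to $\bar Z=(-\frac32,\frac32)+O(\theta^2)$, and $\Lambda$ is constant for it. Subtracting the last identity written for $\bar u$, we get
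\begin{equation}\label{dL2}
(\log\Lambda)'=\theta\big[-\tfrac43Z_1(Z_1-\bar Z_1)+O(\theta^2|Z-\bar Z|+|\varrho|)\big].
\end{equation}
The same formulas hold near $\theta=\pi$ after the reflection $x_3\mapsto-x_3$.

\subsection{The linearised problem}
We linearise \eqref{rad} at $\bar u$, writing $u=\bar u+\delta u_1$, $\sigma=1+\delta\sigma_1$ and $\Gamma=\delta c$. In this subsection we use cylindrical coordinates $(\rho,\varphi,x_3)$, and primes denote derivatives in $\zeta=x_3/\rho=\cot\theta$. Set
\[
\LL\phi=(1-\zeta^2)\phi'+\zeta\phi .
\]
Write $u_1=\rho(\mathsf R(\zeta)\be_\rho+\mathsf U(\zeta)\be_3)$. Incompressibility means $\mathsf U'=\zeta\mathsf R'-2\mathsf R$, and in the frame $(\be_\rho,\be_\varphi,\be_3)$
\[
\DD u_1=aE_0+\tfrac e2E_1-\zeta pE_2,\qquad p=\mathsf R',\quad a=\mathsf U',\quad e=p+\mathsf U-\zeta\mathsf U' .
\]
It follows that
\begin{equation}\label{av}
e'=\LL p,\qquad a'=-v,\quad\text{where }v:=p-\zeta p' .
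\end{equation}
Conversely, a pair $\Psi=(p,e)$ with $e'=\LL p$ determines $u_1$ up to a multiple of $\bar u$.

By Lemma \ref{norm}, the variation of $\Lambda$ is $a$, and that of $S$ is $\sigma_1E_0+\frac e2E_1-\mu\zeta pE_2$. Since
\[
x\cdot\dv S=\LL S_{\rho3}+\zeta(S_{33}-S_{\rho\rho})'+S_{\rho\rho}-S_{\varphi\varphi},
\]
the linearised problem is
\begin{equation}\label{L}
e'=\LL p,\qquad\LL e-\zeta(\mu v+s)=2c,\qquad\text{where }s:=-3\sigma_1' .
\end{equation}
Substituting the first equation into the second, the coefficient of $p'$ is $(1-\zeta^2)^2+\mu\zeta^2>0$. So \eqref{L} is a regular first order system on $\R$, in which $s$ enters only through $\zeta s$. We want a solution with $s>0$ and $v>0$, so that $\sigma_1$ and $a$ both increase with $\theta$.

There are explicit solutions for which $\mu v+s=\kappa^2v$, with $0<\kappa<2$. Let $\omega$ be the root of $(1+\omega)^2=\kappa^2\omega$ on the upper unit half circle, and let $\psi=\sqrt{\zeta^2+\omega}$ be the principal root. Then $\LL\psi=(1+\omega)\zeta/\psi$ and $1+\omega=\kappa\psi(0)$. Given $(\eta,c)\in\R^2$, define $K\in\mathbb C$ by $\re K=-2c$ and $\re(K\omega)=\eta$. The pair
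\[
\Psi^\kappa_{\eta,c}:=\big(2c\zeta+\re(K\psi),\ 2c\zeta+\re(K(1+\omega)\psi)\big),\qquad\text{for which }v=\re(K\omega/\psi),
\]
satisfies $e'=\LL p$ and $\LL e-\kappa^2\zeta v=2c$. We record three properties.
\begin{itemize}
\item[(P1)] $p(0)=v(0)=(\eta-2c)/\kappa$ and $e(0)=\kappa\eta$.
\item[(P2)] As $\zeta\to+\infty$, $p=O(\zeta^{-1})$, $e=\eta\zeta+O(\zeta^{-1})$ and $v=\eta\zeta^{-1}+O(\zeta^{-3})$. If $\eta=0$, then $\zeta^3v$ is analytic in $\zeta^{-2}$ at infinity, with limit $-c$.
\item[(P3)] $v(\zeta)=\lambda_1v(0)+\lambda_2\eta$ for some $\lambda_1(\zeta)>0$ and $\lambda_2(\zeta)\ge0$.
\end{itemize}
The limit in (P2) uses $\omega^2=(\kappa^2-2)\omega-1$. Property (P3) holds because $1/\psi$ lies in the sector spanned by $1/\psi(0)$ and $1$, and is not real. Finally, the reflected pair $\check\Psi(\zeta)=-\Psi(-\zeta)$ solves the same equations with the same $c$, and $v(\zeta)$ becomes $-v(-\zeta)$.

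\begin{lemma}\label{lin}
For $m$ large, there exist a smooth function $s>0$ on $\R$, and solutions $\Psi^+_{\eta,c}$, $\Psi^-_c$ of \eqref{L} on $\R$ depending affinely on $(\eta,c)$, such that:
\begin{enumerate}
\item $s=O(\zeta^{-1})$ at $+\infty$, and $|\zeta|^3s$ is analytic in $\zeta^{-2}$ at $-\infty$, with a positive limit.
\item For $\Psi^+_{\eta,c}$, $p=O(\zeta^{-1})$ and $e=\eta\zeta+O(\zeta^{-1})$ at $+\infty$. For $\Psi^-_c$, $p,e=O(|\zeta|^{-1})$ and $|\zeta|^3v\to c$ at $-\infty$.
\item For each $\zeta$, the affine map $(\eta,c)\mapsto(\Psi^+_{\eta,c}-\Psi^-_c)(\zeta)$ is bijective. Its zero $(\eta_*,c_*)$ satisfies $\eta_*,c_*>0$, and the corresponding solution has $v>0$ on $\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa=\sqrt{2\mu}$, which tends to $0$ as $m\to\infty$, and let $\eta_0=2+2\kappa$. We first build a solution $\Psi_0$ with $c=1$ and a discontinuous coefficient $s_0$.

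On $[0,\infty)$, take $\Psi_0=\Psi^\kappa_{\eta_0,1}$ and $s_0=\mu v$. By (P1) and (P3), $\Psi_0(0)=(2,\kappa\eta_0)$ and $v,s_0>0$.

On $(-\infty,0]$, start from $\check\Psi^1_{0,1}$. Its value at $0$ is $(2,0)$, and its function $v$, denoted by $\check v$, is positive by (P3). Fix $\phi\in C_c^\infty(-2,-1)$, independent of $m$, with $\int\LL\phi=3\int\zeta\phi=1$. Set
\[
\Psi_0=\check\Psi^1_{0,1}+\kappa\eta_0\Big(\phi,\int_{-\infty}^\zeta\LL\phi\Big),\qquad s_0=\frac{\LL e-2}\zeta-\mu v .
\]
Again $\Psi_0(0)=(2,\kappa\eta_0)$. We have $s_0=(1-\mu)\check v$ on $(-\infty,-2]$ and $s_0=(1-\mu)\check v+\kappa\eta_0$ on $[-1,0)$. On $[-2,-1]$, both $v$ and $s_0$ tend uniformly to $\check v$ as $m\to\infty$. We fix $m$ so large that $v,s_0>0$ everywhere. Then $\Psi_0$ solves \eqref{L} on $\R$, and $s_0$ is smooth except for a jump at $0$.

Now let $s$ be smooth and positive, equal to $s_0$ outside $(-\epsilon,\epsilon)$, and bounded independently of $\epsilon$. Then $\zeta(s-s_0)=O(\epsilon)$. Define $\Psi^+_{\eta,c}$ and $\Psi^-_c$ as the solutions of \eqref{L} which coincide respectively with
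\[
\Psi_0+\Psi^{\sqrt\mu}_{\eta-\eta_0,\,c-1}\ \text{ on }[1,\infty),\qquad\Psi_0+\check\Psi^{\sqrt\mu}_{0,\,c-1}\ \text{ on }(-\infty,-1].
\]
Assertions (1) and (2) follow from (P2).

The difference $\Psi^+_{\eta,c}-\Psi^-_c$ solves the homogeneous system, so it suffices to prove (3) at $\zeta=0$. By (P1), the linear part of the map is
\[
(\eta,c)\mapsto\big((\eta-4c)/\sqrt\mu,\ \sqrt\mu\,\eta\big),
\]
which is invertible. The value of the map at $(\eta_0,1)$ is $O(\epsilon)$, hence $(\eta_*,c_*)=(\eta_0,1)+O(\epsilon)$. Compared with $\Psi_0$, the function $v$ changes by $O(\epsilon)$ on $[-1,1]$, by $O(\epsilon\zeta^{-1})$ on $[1,\infty)$ and by $O(\epsilon|\zeta|^{-3})$ on $(-\infty,-1]$. By (P2), it stays positive for small $\epsilon$.
\end{proof}

From now on $m$ and $s$ are fixed, primes are again derivatives in $\theta$, and
\[
\sigma_1(\theta)=-\frac13\int_{-\infty}^{\cot\theta}s\,d\zeta .
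\]
Thus $\sigma_1'>0$ on $(0,\pi)$, and $\theta\sigma_1'$ is bounded near $0$. Near $\pi$, $\sigma_1$ is an analytic function of $(\pi-\theta)^2$ with nonzero derivative. We also fix a closed disc $\mathcal K\subset(0,\infty)^2$ centred at $(\eta_*,c_*)$.

Let us relate \eqref{L} to the unknown $Z$. Given a solution $\Psi$ of \eqref{L}, let $z[\Psi]=(z_1,z_2)$ be $\theta^2$ times the corresponding variation of $Z$. For fixed small $\theta$, this is a linear isomorphism from $\Psi(\cot\theta)$ to $z(\theta)$. Indeed, both are coordinates on the span of $E_0,E_1,E_2$ modulo $B_0$. Linearising \eqref{Z} gives
\begin{equation}\label{z}
\theta z_1'=\theta^2\big(c-\bar Z_1\theta\sigma_1'+\nabla_ZR_1\cdot z\big),\qquad\theta z_2'=-2z_2-6z_1+\theta^2\,\nabla_ZR_2\cdot z ,
\end{equation}
where the gradients are evaluated at $(\theta^2,\bar Z)$.

\begin{lemma}\label{uniq}
A solution of \eqref{z} which is bounded near $0$ is determined by $z_1(0^+)$. If $p=O(\zeta^{-1})$ and $e=\eta\zeta+O(\zeta^{-1})$ at $+\infty$, then $z[\Psi]$ is bounded near $0$ and $z_1(0^+)=\eta/2$.
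\end{lemma}
\begin{proof}
Let $z$ be the difference of two bounded solutions with the same $z_1(0^+)$. Integrating $z_1'$ and $(\theta^2z_2)'$ from $0$ gives $\sup_{(0,\theta]}|z|\le C\theta^2\sup_{(0,\theta]}|z|$, so $z=0$. For the second claim, $z_1/\theta$ is the variation of $N_{r\theta}$, which equals $\frac e2\cos2\theta+O(\theta\zeta|p|)$. Moreover $z_2$ is the variation of $h/f$, which is $O(\theta|e|+\zeta|p|)$.
\end{proof}

\subsection{Solutions issued from the two poles}
Let $(\eta,c)\in\mathcal K$ and let $\delta>0$ be small. We set
\[
\Gamma=\delta c,\qquad\theta_0=\sqrt{\eta\delta/3},\qquad\ell=\delta^3,\qquad h_0(\theta)=-3\tan^2\frac\theta2,\qquad\sigma_0=\frac{\Gamma}{3J(0,h_0)} .
\]
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We define $\sigma$ by
\[
\log\sigma=(1-\chi_\delta)\log\sigma_0+\chi_\delta\log(1+\delta\sigma_1),\qquad\chi_\delta(\theta)=\chi\big((\theta-\theta_0)/\ell\big).
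\]
By \eqref{LJ}, $\sigma_0'>0$ for small $\theta>0$. Also $\sigma_0=O(\delta)$, while $\delta\sigma_1=O(\delta|\log\delta|)$ on $[\theta_0,\pi]$. Hence $\sigma'>0$ on $(0,\pi)$.

On $[0,\theta_0]$, equation \eqref{rad} has the explicit solution
\begin{equation}\label{cap}
f=1,\qquad g=-3\tan(\theta/2),\qquad\gamma=0,\qquad h=h_0 ,
\end{equation}
because then $Q=0$ and $3S_{rr}=\Gamma$. The corresponding field is smooth across the positive axis. Let $u^+$ be its continuation as a solution of \eqref{rad}, and $Z^+$ the associated unknown $Z$.

\begin{lemma}\label{north}
There is a small $\theta_1>0$ such that, for $\delta$ small and all $(\eta,c)\in\mathcal K$, the solution $u^+$ exists on $[0,\theta_1]$, depends continuously on $(\eta,c)$, and satisfies $\Lambda'>0$ on $(0,\theta_1]$. Moreover, uniformly on $\mathcal K$,
\[
\delta^{-1}\theta_1^2(Z^+-\bar Z)(\theta_1)\to z[\Psi^+_{\eta,c}](\theta_1)\quad\text{as }\delta\to0 .
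\]
\end{lemma}
\begin{proof}
We write $Z=Z^+$. All constants are uniform in $\delta$ and in $(\eta,c)\in\mathcal K$. Note that $\delta$ is comparable to $\theta_0^2$.

\emph{Step 1: the interval $[\theta_0,\theta_0+\ell]$.} As long as $|Z|\le10$, we have $|Q'|\le C\sigma\sin\theta$, because $\Gamma\le C\sigma$. Since $Q(\theta_0)=0$ and $\sigma\sin\theta$ increases, it follows that $|q|\le C\ell$. Moreover $\sigma'/\sigma\le C|\log\delta|/\ell$. So \eqref{qk} gives $k'=O(\theta_0)$ and
\begin{equation}\label{layer}
|q|\le C\ell,\qquad|q'|\le C|\log\delta|,\qquad Z=(0,-\tfrac34)+O(\delta).
\end{equation}
In particular, the solution exists on the whole interval.

\emph{Step 2: the interval $[\theta_0+\ell,\theta_1]$.} Put $z=\delta^{-1}\theta^2(Z-\bar Z)$. By \eqref{layer}, $z(\theta_0+\ell)=(\frac\eta2,-\frac{3\eta}4)+O(\delta)$. As long as $|Z|\le10$, we have $\varrho=O(\delta)$, and \eqref{Z} gives
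\begin{equation}\label{zd}
\theta z_1'=\theta^2(\varrho/\delta+M_1\cdot z),\qquad\theta z_2'=-2z_2-6z_1+\theta^2M_2\cdot z .
\end{equation}
Here $M_i$ is the mean of $\nabla_ZR_i$ on the segment from $\bar Z$ to $Z$, and it is bounded. As long as also $|z|\le3\eta$, integration yields
\begin{equation}\label{zest}
z_1=\frac\eta2+O(\theta^2),\qquad z_2=-\frac{3\eta}2+\frac{3\eta}4\frac{\theta_0^2}{\theta^2}+O(\theta^2).
\end{equation}
Since $Z=\bar Z+3\theta_0^2z/(\eta\theta^2)$, these formulas improve both bounds $|Z|\le10$ and $|z|\le3\eta$, provided $\theta_1$ is small. So the solution exists up to $\theta_1$, it depends continuously on the parameters, and
\begin{equation}\label{Z1}
Z_1=-\tfrac32\big(1-\theta_0^2/\theta^2\big)+O(\theta^2).
\end{equation}

Let $\delta\to0$ along a sequence for which $(\eta,c)$ converges. By \eqref{zd}, a subsequence of $z$ converges locally uniformly on $(0,\theta_1]$, while $Z\to\bar Z$. The limit is a bounded solution of \eqref{z}, and $z_1(0^+)=\eta/2$ by \eqref{zest}. By Lemma \ref{uniq}, it is $z[\Psi^+_{\eta,c}]$. This proves the stated convergence.

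\emph{Step 3: monotonicity of $\Lambda$.} On $(0,\theta_0]$ we have $\log\Lambda=L(0,h_0)$, so $\Lambda'>0$ by \eqref{LJ}. On $[2\theta_0,\theta_1]$, \eqref{Z1} gives $Z_1\le-1$ if $\theta_1$ is small. Then \eqref{dL2} and \eqref{zest} yield, after decreasing $\theta_1$ if necessary,
\[
(\log\Lambda)'=\frac\delta\theta\Big[-\frac43Z_1z_1+O(\theta^2)\Big]>0 .
\]

It remains to treat $[\theta_0,2\theta_0]$, where we use \eqref{dL}. On $[\theta_0+\ell,2\theta_0]$, \eqref{Z} and \eqref{Z1} give
\[
q'=-\tfrac32(1+\theta_0^2/\theta^2)+O(\delta)\le-1,\qquad n+L_1q'=-\theta_0^2/\theta^2+O(\delta)\in[-2,-\tfrac15].
\]
Together with \eqref{layer}, this shows that on the whole of $[\theta_0,2\theta_0]$
\[
2q(n+L_1q')\ge\tfrac25(\theta-\theta_0)-C\ell|\log\delta| .
\]
On the same interval $|L_2k'|\le C\theta_0^3$. Hence $\Lambda'>0$ when $\theta-\theta_0\ge\theta_0^2$.

When $\theta-\theta_0\le\theta_0^2$, we have $Z=(0,-\frac34)+O(\theta_0)$ by \eqref{layer} and \eqref{zest}. Then \eqref{LJ} and \eqref{qk} give
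\[
L_2=-\tfrac\mu4\theta_0^2(1+o(1)),\qquad k'=-\tfrac32\theta_0(1+o(1)).
\]
So $L_2k'\ge\frac\mu4\theta_0^3$, which dominates $\ell|\log\delta|$. Again $\Lambda'>0$.
\end{proof}

At the other pole we use the Briot--Bouquet theorem, see e.g.\ \cite[Chapter 4]{IKSY}. Let $\mathcal F(t,Z,\lambda)$ be analytic, and let $Z^0(\lambda)$ be an analytic solution of $\mathcal F(0,Z^0,\lambda)=0$. Suppose that $\partial_Z\mathcal F(0,Z^0,\lambda)$ has no positive integer eigenvalue. Then $t\,dZ/dt=\mathcal F$ has a unique solution analytic near $t=0$ with value $Z^0(\lambda)$, and this solution is analytic in $\lambda$.

\begin{lemma}\label{south}
For $\delta$ small and $(\eta,c)\in\mathcal K$, equation \eqref{rad} has a solution $u^-$ on $[\theta_1,\pi]$ which is smooth across the negative axis and depends smoothly on $(\delta,c)$. It equals $\bar u$ for $\delta=0$, and its derivative in $\delta$ at $0$ corresponds to $\Psi^-_c$. In particular, uniformly on $[\theta_1,\pi]$ and in $c$,
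\begin{equation}\label{southL}
\frac{d\Lambda}{d(\cos\theta)}=-\delta\,\frac{v}{\sin^3\theta}+O(\delta^2),
\end{equation}
where $v$ is the function \eqref{av} associated with $\Psi^-_c$.
\end{lemma}
\begin{proof}
On $[\theta_1,\pi]$ we have $\sigma=1+\delta\sigma_1$. After reflection, \eqref{Z} has the above form in the variable $t=\theta^2$, with parameter $\lambda=(\delta,c)$ and eigenvalues $-1,-2$. We thus obtain $Z$, analytic in $(\theta^2,\delta,c)$ and equal to $\bar Z$ when $\delta=0$.

We recover $f$ from $(\log f)'=2qn$ and $f(0)=1$, and then $g=-\frac12(h+3f)\tan\theta$. Both $f$ and $g/\theta$ are analytic in $\theta^2$, so the field is smooth across the axis. The regular system for $(f,g,Q)$ continues it up to $\theta_1$, with smooth dependence on the parameters.

The derivative in $\delta$ at $0$ solves \eqref{L}. In the reflected variables its function $z$ is $O(\theta^2)$. So it corresponds to $\Psi^-_c$, by Lemma \ref{lin}(2) and Lemma \ref{uniq} with $\eta=0$. Finally, $\Lambda$ is a smooth function of $(\cos\theta,\delta,c)$, and \eqref{southL} follows from \eqref{av} and $d\zeta/d(\cos\theta)=\sin^{-3}\theta$.
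\end{proof}

\subsection{Proof of Proposition \ref{core}}\label{SSmatch}
Let $Z^-$ be the unknown $Z$ of $u^-$ near $\theta_1$. By Lemmas \ref{north} and \ref{south}, the continuous maps
\[
\mathcal K\ni(\eta,c)\longmapsto\delta^{-1}\theta_1^2(Z^+-Z^-)(\theta_1)\in\R^2
\]
converge uniformly, as $\delta\to0$, to $(z[\Psi^+_{\eta,c}]-z[\Psi^-_c])(\theta_1)$. By Lemma \ref{lin}(3), this limit is an affine bijection vanishing at the centre of $\mathcal K$. By Brouwer's degree, the maps have zeros $(\eta_\delta,c_\delta)$ for small $\delta$, and these zeros tend to $(\eta_*,c_*)$.

For such parameters, multiply $u^-$ by the positive constant which makes the two values of $f$ agree at $\theta_1$. Then $(f,g,Q)$ agree at $\theta_1$. So $u^+$ and $u^-$ form a single solution $u$ of \eqref{rad}, smooth in $\R^3\setminus\{0\}$, with $\Gamma=\delta c_\delta>0$.

For $c=c_*$, the function $v/\sin^3\theta$ is continuous and positive on $[\theta_1,\pi]$, by Lemma \ref{lin}(2)--(3). Hence, for a small fixed $\delta$, \eqref{southL} gives $d\Lambda/d(\cos\theta)<0$ on $[\theta_1,\pi]$. With Lemma \ref{north}, we find that $\Lambda$ increases strictly from $1$ to some $\Lambda_1>1$. We may therefore define $\Sigma$ on $[1,\Lambda_1]$ by $\Sigma(\Lambda(\theta))=\sigma(\theta)$.

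On $(0,\pi)$, both $\Lambda'$ and $\sigma'$ are positive. Near $\theta=0$, by \eqref{LJ} and \eqref{cap}, $\Lambda$ and $\sigma$ are smooth functions of $h_0^2$ with positive derivatives. Near $\theta=\pi$, they are smooth functions of $\cos\theta$ with negative derivatives. Thus $\Sigma$ is smooth on the closed interval, with $\Sigma,\Sigma'>0$.\qed

\subsection{Proof of Theorem \ref{T1}}\label{SSpot}
Let $u$ and $\Sigma$ be given by Proposition \ref{core}. Extend $\Sigma$ to a bounded smooth function on $[0,\infty)$ with $\Sigma,\Sigma'>0$, and put $\Phi(t)=\int_{1/2}^t\Sigma$. For $K>0$ and $0<\lambda\le1$, let
\[
\widetilde W(A)=K\lambda^2\,\Phi(\Lambda(A/\lambda)).
\]
Away from $0$, this function is smooth and isotropic. Its Hessian is
\[
K(\Sigma'\,\nabla\Lambda\otimes\nabla\Lambda+\Sigma\,\nabla^2\Lambda),
\]
evaluated at $A/\lambda$, and it is positive definite by Lemma \ref{norm}.

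We have $\Phi(\frac14)<0<\Phi(1)$, $\Phi(t)\le Ct$, $W_0\ge\frac{c_1}2|A|^2$, and $W_0\le C|A|^2$ on bounded sets. So we can fix $K$, and then $R$, both independent of $\lambda$, such that
\begin{align*}
\widetilde W&\ge W_0+2\lambda^2&&\text{if }1\le\Lambda(A/\lambda)\le\Lambda_1,\\
\widetilde W&\le W_0-2\lambda^2&&\text{if }\Lambda(A/\lambda)\le\tfrac14\text{ or }|A|\ge R\lambda .
\end{align*}
Let $\vartheta$ be smooth and convex, with $\vartheta(t)=0$ for $t\le-1$ and $\vartheta(t)=t$ for $t\ge1$. Define
\[
W=W_0+\lambda^2\,\vartheta\big((\widetilde W-W_0)/\lambda^2\big).
\]
Then $W$ is smooth and isotropic, and it equals $W_0$ outside a compact subset of $\{0<|A|<R\lambda\}$. Since $0\le\vartheta'\le1$ and
\[
\nabla^2W\ge\vartheta'\,\nabla^2\widetilde W+(1-\vartheta')\nabla^2W_0 ,
\]
it satisfies $\mathcal H_1$. Moreover $|\nabla W-\nabla W_0|\le C\lambda$. We choose $\lambda$ so that $R\lambda\le\varepsilon$ and $C\lambda\le\varepsilon$.

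The field $\frac\lambda2u$ satisfies $A(\frac\lambda2u)=\lambda\DD u$, and $W=\widetilde W$ near these matrices. Therefore
\[
\nabla W\big(A(\tfrac\lambda2u)\big)=\tfrac23K\lambda\,\Sigma(\Lambda(\DD u))N(\DD u),
\]
and the Stokes system holds in $\R^3\setminus\{0\}$. It holds across the origin too, since the stress is bounded and the pressure is $O(|\log r|)$. The field is not linear because $\Lambda(\DD u)$ is not constant.\qed

\section{A singular steady flow with a smooth force}\label{S5}
Let $W,u,\mathbf P$ be as in Theorem \ref{T1}. The term $(u\cdot\nabla)u$ is homogeneous of degree one, so it cannot be expected to be smooth. We remove it by correcting $u$ to all orders.

Let $\mathcal C_k$ be the space of finite sums of terms $r^k(\log r)^jG(x/r)$, with $j\in\mathbb N$ and $G$ smooth. Set $\mathbb C(x)=\nabla^2W(A(u)(x))$, which is smooth away from $0$, zero-homogeneous and positive definite, and
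\[
\mathcal P(U,\Pi)=\big(-\dv(\mathbb C\,A(U)^\circ)+\nabla\Pi,\ -\dv U\big).
\]

\begin{lemma}\label{cone}
For every $G\in\mathcal C_{k-2}$ there exist $U\in\mathcal C_k$ and $\Pi\in\mathcal C_{k-1}$ such that $\mathcal P(U,\Pi)=(G,0)$ in $\R^3\setminus\{0\}$.
\end{lemma}
\begin{proof}
For $z\in\mathbb C$ and functions $U,\Pi$ on the unit sphere, let $\mathfrak A(z)(U,\Pi)$ be the restriction to the sphere of $\mathcal P(r^zU,r^{z-1}\Pi)$. Like the Stokes system, $\mathcal P$ is elliptic in the sense of Douglis and Nirenberg. Hence
\[
\mathfrak A(z):H^{j+2}\times H^{j+1}\to H^j\times H^{j+1},\qquad j\in\mathbb N,
\]
is an analytic family of Fredholm operators on the sphere, whose principal part does not depend on $z$.

For $z=-\frac12$, apply Green's formula on $\{1<r<2\}$. The two boundary terms cancel by homogeneity, so $\mathfrak A(-\frac12)$ is formally self-adjoint. The same formula shows that an element of its kernel satisfies $A(r^{-1/2}U)=0$. Then $r^{-1/2}U$ is a rigid motion, so $U=0$, and next $\Pi=0$. Thus $\mathfrak A(-\frac12)$ is invertible. By the analytic Fredholm theorem, $\mathfrak A(z)^{-1}$ is meromorphic in $z$.

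For $G=r^{k-2}(\log r)^jG_0(x/r)$, let $(U_z,\Pi_z)=\mathfrak A(z)^{-1}(G_0,0)$. The real part of
\[
\operatorname*{Res}_{z=k}\ \frac{j!}{(z-k)^{j+1}}\,\big(r^zU_z,\ r^{z-1}\Pi_z\big)
\]
is the required solution.
\end{proof}

\subsection*{Construction of $y_*$ and $F_*$}
Write $\mathcal E(y,\Pi)=(y\cdot\nabla)y-\dv\Ss(A(y))+\nabla\Pi$. We insert the formal sums
\[
y=\sum_{k\ge0}U_k,\qquad\Pi=\sum_{k\ge0}\Pi_k,\qquad U_k\in\mathcal C_{2k+1},\quad\Pi_k\in\mathcal C_{2k},\quad\dv U_k=0,
\]
with $U_0=u$ and $\Pi_0=\mathbf P$. Expand $\Ss$ at $A(u)$ by Taylor's formula. Then $\mathcal E$ has an expansion whose $k$-th term belongs to $\mathcal C_{2k-1}$.

The term $k=0$ vanishes by Theorem \ref{T1}. For $k\ge1$, the $k$-th term is the first component of $\mathcal P(U_k,\Pi_k)$ plus an expression involving only $U_0,\dots,U_{k-1}$. By Lemma \ref{cone} and induction, we can make all these terms vanish.

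We sum the series by Borel's method. We have $U_k=\operatorname{curl}\Theta_k$, where
\[
\Theta_k(x)=\int_0^1t\,U_k(tx)\times x\,dt\in\mathcal C_{2k+2}.
\]
Let $\chi_0$ be a smooth cut-off, equal to $1$ near $0$ and supported in the unit ball. Let $r_0\le1$ be such that the closed ball of radius $r_0$ centred at $0$ lies in $D$. Choose radii $r_k\le r_0$ decreasing to $0$ so fast that, for $k\ge1$ and $j\le k+2$,
\[
|\nabla^j(\chi_0(x/r_k)\Theta_k)|\le2^{-k}r^{2k+1-j},\qquad|\nabla^j(\chi_0(x/r_k)\Pi_k)|\le2^{-k}r^{2k-1-j}.
\]
Set
\[
y_*=\operatorname{curl}\sum_{k\ge0}\chi_0(x/r_k)\Theta_k,\qquad\mathbf P_*=\sum_{k\ge0}\chi_0(x/r_k)\Pi_k,\qquad F_*=\mathcal E(y_*,\mathbf P_*).
\]
The sums are locally finite away from the origin. At the origin, they admit the formal series as asymptotic expansions, which can be differentiated term by term. Hence every derivative of $F_*$ is $O(r^j)$ for all $j$, and so $F_*\in C_c^\infty(D)$.

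Moreover $\nabla y_*=\nabla u+O(r)$, and $\|\nabla y_*\|_\infty\le C$ independently of $r_0$. As in Subsection \ref{SSpot}, the equation holds across the origin. This proves Theorem \ref{T2}, except for its last assertion.

\section{Stability and formation of the singularity}\label{S6}
\subsection{A stability result}\label{SSstab}
The next lemma is the deterministic form of the weighted stability estimate in \cite[Section 4]{TC}.

\begin{lemma}\label{stab}
Let $y_1,y_2$ be solutions of \eqref{I} with forces $F_1,F_2$, and let $w=y_1-y_2$. Then
\begin{equation}\label{en}
\frac12\frac d{dt}\|w\|_2^2+\nu_0\|\nabla w\|_2^2+\frac{\nu_0}2\|A(w)\|_4^4\le|b(w,y_2,w)|+(F_1-F_2,w),
\end{equation}
and
\begin{equation}\label{weight}
\|w(t)\|_2\le\exp\Big(C\int_0^t\|\nabla y_2\|_3^2\,ds\Big)\Big(\|w(0)\|_2+\int_0^t\|F_1-F_2\|_2\,ds\Big).
\end{equation}
\end{lemma}
\begin{proof}
Test the difference of the equations with $w$. Inequality \eqref{en} follows from \eqref{mono}, from $\|A(w)\|_2^2=2\|\nabla w\|_2^2$ and from $b(y_1,w,w)=0$. Next,
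\[
|b(w,y_2,w)|\le\|w\|_6\|\nabla y_2\|_3\|w\|_2\le\nu_0\|\nabla w\|_2^2+C\|\nabla y_2\|_3^2\|w\|_2^2 ,
\]
and Gronwall's lemma gives \eqref{weight}.
\end{proof}

Let $y_2=y_*$ and $F_1=F_2=F_*$. Then
\[
|b(w,y_*,w)|\le\|\nabla y_*\|_{3/2}\|w\|_6^2\le Cr_0^2\|\nabla w\|_2^2 .
\]
We fix $r_0$ with $Cr_0^2\le\nu_0/2$. By \eqref{en} and Poincar\'e's inequality, $w$ decays exponentially in $H$. This completes the proof of Theorem \ref{T2}.

\subsection{Proof of Theorem \ref{T3}}\label{SSfin}
We first show that the distance to $y_*$ can be halved in any short time $\tau$, by a smooth force whose cost is polynomial in $1/\tau$.

\begin{lemma}\label{half}
Let $M,T>0$. There exist constants $C_k,m_k$, $k\in\mathbb N$, with the following property. Let $0<\tau\le T$ and $y_0\in H$, with $d:=\|y_0-y_*\|_2\le M$. Then there is $G\in C_c^\infty(\overline D\times(0,\tau))$ such that $\|G\|_{C^k}\le C_k\tau^{-m_k}d$ for all $k$, and the solution with force $F_*+G$ satisfies $\|y(\tau)-y_*\|_2\le d/2$.
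\end{lemma}
\begin{proof}
Let $P_\lambda$ be the orthogonal projection of $H$ onto the Stokes eigenfunctions with eigenvalues at most $\lambda$, where
\[
\lambda=1+\frac2{\nu_0}\Big(\|\nabla y_*\|_\infty+\frac2\tau\Big)\le\frac C\tau .
\]
By elliptic regularity, $\|P_\lambda\phi\|_{H^j}\le C_j\lambda^{j/2}\|\phi\|_2$. In particular $\|P_\lambda\phi\|_{C^1}\le C\lambda^{3/2}\|\phi\|_2$.

Let $\tilde y=y_*+\tilde w$ be the solution on $[0,\tau]$ with initial value $y_0$ and with the feedback force
\[
F_*+\widetilde G,\qquad\widetilde G=-\tfrac{\nu_0\lambda}2P_\lambda\tilde w .
\]
Since $\|\nabla\tilde w\|_2^2+\lambda\|P_\lambda\tilde w\|_2^2\ge\lambda\|\tilde w\|_2^2$, inequality \eqref{en} gives
\[
\frac12\frac d{dt}\|\tilde w\|_2^2+\frac2\tau\|\tilde w\|_2^2+\frac{\nu_0}2\big(\|\nabla\tilde w\|_2^2+\|A(\tilde w)\|_4^4\big)\le0 .
\]
Therefore
\begin{equation}\label{fb}
\|\tilde w(t)\|_2\le\exp(-2t/\tau)\,d,\qquad\int_0^\tau\big(\|\nabla\tilde w\|_2^2+\|A(\tilde w)\|_4^4\big)dt\le d^2/\nu_0 .
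\end{equation}

It remains to smooth $\widetilde G$ in time. As $A(y_*)$ is bounded, $\mathcal H_2$ gives
\[
|\Ss(A(\tilde y))-\Ss(A(y_*))|\le C\big(|A(\tilde w)|+|A(\tilde w)|^3\big).
\]
Testing the equation of $\tilde w$ with elements of $P_\lambda H$, we find
\[
\|\partial_tP_\lambda\tilde w\|_2\le C\lambda^{3/2}\big(\|A(\tilde w)\|_1+\|A(\tilde w)\|_3^3+\|\tilde w\|_2+\|\tilde w\|_2^2\big).
\]
By \eqref{fb} and $d\le M$, it follows that
\[
\sup_{[0,\tau]}\|\widetilde G\|_2+\int_0^\tau\|\partial_t\widetilde G\|_2\,dt\le C\lambda^{5/2}d .
\]

For $\ell\le\tau/8$, let $G$ be the mollification in time, at scale $\ell$, of $\widetilde G\,\mathbf 1_{[2\ell,\tau-2\ell]}$. Then
\[
\int_0^\tau\|G-\widetilde G\|_2\,dt\le C\ell\lambda^{5/2}d,\qquad\|\partial_t^iG\|_{H^j}\le C_{i,j}\,\ell^{-i}\lambda^{1+j/2}d .
\]
By \eqref{fb} and Korn's inequality, $\int_0^\tau\|\nabla\tilde y\|_3^2\,dt\le C$. So \eqref{weight}, with $y_2=\tilde y$, shows that the solution with force $F_*+G$ satisfies
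\[
\|y(\tau)-\tilde y(\tau)\|_2\le C\ell\lambda^{5/2}d .
\]
Choose $\ell=\epsilon\lambda^{-5/2}$, with $\epsilon>0$ independent of $\tau$ and so small that $\ell\le\tau/8$ and the last bound is at most $d/4$. Since $\exp(-2)+\frac14<\frac12$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
On $[0,T/2]$ take $F=\chi_1(t)F_*$, where $\chi_1$ is smooth, vanishes on $[0,T/4]$ and equals $1$ near $T/2$. Let
\[
M=1+\|y(T/2)-y_*\|_2,\qquad t_n=T-\frac T{2n},\quad n\ge1 .
\]
We apply Lemma \ref{half} successively on the intervals $[t_n,t_{n+1}]$, whose lengths are $T/(2n(n+1))$. This defines $F=F_*+G_n$ on $[t_n,t_{n+1}]$, with $G_n$ vanishing near both endpoints, and
\[
\|y(t_n)-y_*\|_2\le2^{1-n}M,\qquad\|G_n\|_{C^k}\le C_k'\,n^{2m_k}\,2^{-n}.
\]
Thus every derivative of $F-F_*$ tends uniformly to zero as $t\uparrow T$. Setting $F=F_*$ for $t\ge T$, we obtain $F\in C^\infty(\overline D\times[0,\infty))$.

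The solution with this force is continuous in time with values in $H$, so $y(T)=\lim_ny(t_n)=y_*$. By uniqueness, $y(t)=y_*$ for all $t\ge T$.
\end{proof}

\end{document}
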